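\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\Int}{{\rm Int}}
\newcommand{\Bir}{{\rm Bir}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\env}{{\rm env}}
\newcommand{\res}{{\rm res}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\g}{\mathfrak g}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\git}{/\!\!/}
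\renewcommand\thesubsection{\arabic{subsection}}

\begin{document}

\title[Superrigidity of algebraic actions]{Superrigidity of actions\\ of automorphism groups of free groups\\ on algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a subgroup of finite index in $\Aut(F_n)$ or $\Out(F_n)$, $n\geqslant 9$. We prove that, in characteristic zero, every irreducible variety with a faithful birational action of $\Gamma$ admits a $\Gamma$-equivariant dominant rational map to a component of a character variety $\Hom(F_n,G)\git G$, where $G$ is the automorphism group of a nonzero semisimple Lie algebra. There is no restriction on the dimension of the variety. This is a converse to the construction of faithful actions studied by V.~L.~Popov. As applications, we show that the primitive faithful actions are generically finite covers of components of character varieties, that $\Aut(F_n)$ has no primitive faithful actions, and that the faithful actions of $\Out(F_n)$ of least dimension are, up to birational equivalence and finite index, the quotients of the $\SL_2$-character variety by groups of sign changes.
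\end{abstract}

\maketitle

\subsection{Introduction}

Groups of automorphisms and of birational self-maps of algebraic varieties contain finitely generated groups that are not linear. A basic example is the automorphism group $\Aut(F_n)$ of a free group of rank $n\geqslant 3$, whose nonlinearity was proved by Formanek and Procesi \cite{FP92}. Popov \cite{Po22} showed that, for $n\geqslant2$, an algebraic group $G$ and a finite group $R\subseteq\Aut(G)$, the action of $\Aut(F_n)$ on $\Hom(F_n,G)\git R$ is faithful exactly when $G^0$ is nonsolvable. He also raised the general problem of describing the varieties on which a given group acts faithfully, and their extreme parameters. For the groups at hand, this problem has two parts.

\vskip 1.5mm

(Q1) Does every faithful action of $\Aut(F_n)$ or $\Out(F_n)$ on an algebraic variety have its source in representations of $F_n$?

\vskip 1mm

(Q2) What is the least dimension of such a variety, and which varieties attain it?

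\vskip 1.5mm

We answer both questions for $n\geqslant 9$. Below, $k$ is an algebraically closed field of characteristic zero.

We first fix the model actions. For a semisimple Lie algebra $\g$ over $k$, put
\[
G=\Aut(\g),\qquad \Ch_n(\g)=\Hom(F_n,G)\git G .
\]
The group $\Aut(F_n)$ acts on this character variety by $\gamma\cdot[\rho]=[\rho\circ\gamma^{-1}]$, and $\Int(F_n)$ acts trivially. Every irreducible component has dimension $(n-1)\dim\g$. The group $G$ may be disconnected; this is how representations of subgroups of finite index in $F_n$ enter.

Given a basis $x_1,\ldots,x_n$ of $F_n$ and a word $w$ not involving $x_i$, let $\nu_i(w)$ be the automorphism that maps $x_i$ to $x_iw$ and fixes the other $x_j$. The map $\nu_i$ is an injective homomorphism. Our main result is the following.

\begin{theorem}\label{main}
Let $n\geqslant 9$, and let a subgroup $\Gamma$ of finite index in $\Aut(F_n)$ act by birational self-maps on an irreducible variety $X$ over $k$. The following properties are equivalent:
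\begin{enumerate}[\rm(a)]
\item the kernel of the action is contained in $\Int(F_n)$;
\item for some basis of $F_n$, the image of $\Gamma\cap\nu_3(\langle x_1,x_2\rangle)$ in $\Bir(X)$ is not virtually solvable;
\item there are a semisimple Lie algebra $\g\neq0$ and a $\Gamma$-equivariant rational map $X\dashrightarrow\Ch_n(\g)$ whose image is dense in an irreducible component.
\end{enumerate}
\end{theorem}

Thus (c) holds for every faithful action of a subgroup of finite index in $\Aut(F_n)$, and it characterizes faithfulness for subgroups of finite index in $\Out(F_n)$. For linear actions, (b) never holds: this is the theorem of Formanek and Procesi. Theorem \ref{main} says that the character varieties are the only reason why their conclusion can fail for a birational action.

An action on $X$ is called {\it primitive} if there is no equivariant dominant rational map $X\dashrightarrow Y$ with $0<\dim Y<\dim X$.

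\begin{corollary}\label{prim}
Let $n\geqslant 9$.
\begin{enumerate}[\rm(a)]
\item If a subgroup of finite index in $\Out(F_n)$ acts on $X$ faithfully and primitively, then $X$ is equivariantly generically finite over a component of some $\Ch_n(\g)$. In particular, $\dim X=(n-1)\dim\g$.
\item A subgroup of finite index in $\Aut(F_n)$ has no primitive faithful birational action.
\end{enumerate}
\end{corollary}

Our second result concerns (Q2). The group $\Hom(F_n,\{\pm1\})$ acts on $\Hom(F_n,\SL_2)\git\SL_2$ by sign changes.

\begin{theorem}\label{min}
Let $n\geqslant 9$, and let a subgroup $\Gamma$ of finite index in $\Out(F_n)$ act faithfully on an irreducible variety $X$ by birational self-maps. Then $\dim X\geqslant 3n-3$. If equality holds, then $X$ is birationally isomorphic to the quotient of $\Hom(F_n,\SL_2)\git\SL_2$ by a subgroup of $\Hom(F_n,\{\pm1\})$, equivariantly for a subgroup of finite index in $\Gamma$.
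\end{theorem}

Following \cite{Po22}, let ${\rm Var}_k(S)$ be the least dimension of an irreducible variety whose automorphism group contains a group $S$, and let ${\rm Crem}_k(S)$ be the least rank of a Cremona group containing $S$.

\begin{corollary}\label{dims}
For $n\geqslant 9$, both numbers are equal to $3n-3$ if $S=\Out(F_n)$, and to $3n-2$ if $S=\Aut(F_n)$.
\end{corollary}

The upper bounds $3n-3$ and $3n$ for these two groups are proved in \cite{Po22}, and the lower bound $n-2$ for $\Out(F_n)$ is due to Cantat and Xie \cite{CX18}. In the linear setting, Hanany \cite{Ha26} recently sharpened \cite{FP92} by proving that $\Int(F_n)$, $n\geqslant 3$, has virtually unipotent image in every complex representation of $\Aut(F_n)$. The dynamics of $\Aut(F_n)$ on representations into a fixed compact group is studied, for large $n$, in \cite{CDM26}.

The proof of Theorem \ref{main} starts with the $p$-adic method of Bass--Lubotzky, Bell, Poonen and Cantat--Xie \cite{BL83}, \cite{Be06}, \cite{Pn14}, \cite{CX18}, which replaces automorphisms by analytic vector fields. We then use the relation on which \cite{FP92} is based: the homomorphism $\nu_i\nu_j$ is conjugate to $\nu_i$. Combined with the Noetherian property of differential operators, it gives linear representations of free factors of $F_n$ over a field of $p$-adic meromorphic functions (Section \ref{s:fin}). A degeneration argument (Section \ref{s:deg}) shows that their semisimple parts are generic, and this allows us to glue them (Section \ref{s:glue}). Finally, we prove that the traces of the resulting representation are algebraic functions on $X$ (Sections \ref{s:crit} and \ref{s:alg}). This step uses auxiliary polynomials in the tradition of Schneider--Lang and of Bost \cite{Bo01}, together with the comparison of symbolic and ordinary powers \cite{ELS01}, \cite{HH02}.

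The proof of Theorem \ref{main} is completed in Section \ref{s:main}. The other statements are proved in Section \ref{s:cor}.

\subsection{Conventions and notation}\

Fields have characteristic zero, and $\overline K$ is an algebraic closure of $K$.

$G^0$ is the identity component of an algebraic group $G$.

$N^{(m)}$ is the $m$th derived subgroup of a group $N$.

$F_J=\langle x_j\mid j\in J\rangle$ for a basis $x_1,\ldots,x_n$ and $J\subseteq\{1,\ldots,n\}$.

An automorphism $\gamma$ of a variety acts on functions by $\gamma f=f\circ\gamma^{-1}$.

If $\rho$ is a representation over a field and $\sigma$ is an automorphism of this field, then $\sigma\rho$ is the twist of $\rho$ by $\sigma$.

\subsection{Dense representations}\label{s:dense}

Let $\Omega$ be an algebraically closed field, and let $\g$ be a semisimple Lie algebra over $\Omega$, possibly zero. A homomorphism $\rho\colon A\to\Aut(\g)$ is called {\it dense} if the Zariski closure of its image contains $\Aut(\g)^0$. Isomorphisms of such homomorphisms are the intertwining isomorphisms of Lie algebras. The centralizer of $\Aut(\g)^0$ in $\Aut(\g)$ is trivial, so there is at most one isomorphism between two dense representations. This gives the following.

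\begin{lemma}\label{uniq}
Let $A$ be generated by subgroups $A_j$, all containing a subgroup $B$. Let $\rho\colon A\to\Aut(\g)$ and $\rho'\colon A\to\Aut(\g')$ be homomorphisms. If $\rho|_B$ is dense and $\rho|_{A_j}\cong\rho'|_{A_j}$ for all $j$, then $\rho\cong\rho'$.
\end{lemma}

A {\it germ} of $A$ is a dense representation, on a simple Lie algebra, of a subgroup of finite index in $A$. Two germs are identified if they are isomorphic on a smaller subgroup of finite index. The group $A$ acts on its germs by conjugation. The simple ideals of a dense representation of $A$ give a finite $A$-stable set of distinct germs. Conversely, by Goursat's lemma and the uniqueness of isomorphisms, every finite $A$-stable set of germs comes from exactly one dense representation of $A$.

Let $\pi$ be a finite-dimensional linear representation of a group, and let $H$ be the Zariski closure of its image. The adjoint action on the quotient of ${\rm Lie}(H)$ by its radical is a dense representation, the {\it envelope} $\env(\pi)$. Let $s(\pi)$ be its dimension and $\Sigma(\pi)$ its set of germs. Composing $\pi$ with a homomorphism of $H$ that has virtually solvable kernel does not change the envelope. Hence
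\[
\env(\pi|_B)=\env(\env(\pi)|_B)
\]
for each subgroup $B$. Also $\Sigma(\pi^*)=\Sigma(\pi)$ and $\Sigma(\pi\oplus\pi')=\Sigma(\pi)\cup\Sigma(\pi')$, so $\Sigma(\pi)$ is the union of the sets $\Sigma$ of the composition factors of $\pi$. The last description defines $\Sigma$ for any locally finite representation with finitely many isomorphism classes of composition factors. For a representation over a nonclosed field, we first pass to the algebraic closure.

Now let $A=F_r$, $r\geqslant2$, and $G=\Aut(\g)$, so that $\Hom(A,G)=G^r$. A dense representation has trivial stabilizer in $G$, and its orbit is closed by the Hilbert--Mumford criterion (see \cite{Ri88}). So its orbit is a whole fiber of $G^r\to\Ch_r(\g)$, and near this fiber the quotient map is a principal $G$-bundle \cite{Lu73}.

Assume that $\Omega\supseteq\C$, and regard $G$ as a group defined over $\C$. For $\rho\in G(\Omega)^r$, let $\V(\rho)$ be the smallest closed $\C$-subvariety of $G^r$ containing the $G^0(\Omega)$-orbit of $\rho$. It is irreducible. We call $\rho$ {\it generic} if $\V(\rho)$ is a component of $G^r$. In this case $[\rho]$ is a generic point over $\C$ of a component of $\Ch_r(\g)$.

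We call a dense $\rho$ {\it invariant} if, for each $\varphi$ in a subgroup of finite index in $\Aut(A)$, there is $\sigma\in\Aut(\Omega/\C)$ with $\rho\circ\varphi\cong\sigma\rho$. Such $\varphi$ permute the finitely many $G$-conjugates of $\V(\rho)$, so $\V(\rho)$ is preserved by a subgroup of finite index in $\Aut(A)$. If $\rho$ is invariant and $B$ is a free factor, then $\env(\rho|_B)$ is invariant.

\begin{lemma}\label{gen}
\begin{enumerate}[\rm(a)]
\item The restriction of a generic $\rho$ to any free factor of rank $\geqslant2$ is generic and dense.
\item Let $\rho$ be invariant, let $B$ be generated by a part of a basis, and let $H$ be the closure of $\rho(B)$. If, for the remaining basis elements $y$, we replace $\rho(y)$ by $h_y\rho(y)$ with $h_y\in H^0$, we obtain a point of $\V(\rho)$.
\item If $\rho$ is invariant and is dense on every subgroup generated by $r-1$ elements of a fixed basis, then $\rho$ is generic.
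\end{enumerate}
\end{lemma}

\begin{proof}
(a) Genericity of the restriction is clear, so it suffices to prove that a generic $\rho$ is dense. Suppose that the closure $H$ of its image does not contain $G^0$. If $H$ is not reductive, it normalizes a proper parabolic subgroup of $G^0$ by the Borel--Tits theorem. If $H$ is reductive, it is conjugate to a subgroup defined over $\C$, because reductive groups and their homomorphisms are rigid. In both cases a conjugate of $\rho$ takes values in a $\C$-subgroup $P$ with $\dim P<\dim G$. Then
\[
\dim\V(\rho)\leqslant\dim G+(r-1)\dim P<r\dim G,
\]
a contradiction.

(b) The automorphisms $y\mapsto w_yy$ preserve $\V(\rho)$ when all $w_y$ lie in a suitable subgroup of finite index in $B$. Now take the Zariski closure.

(c) By (b), applied to all conjugates of $\rho$, the variety $\V(\rho)$ is stable under left multiplication by $G^0$ in each coordinate.
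\end{proof}

\subsection{Invariant representations and free factors}\label{s:deg}

The next lemma comes from the familiar correspondence between closed polygons and stability (cf.\ \cite{KLM09}).

\begin{lemma}\label{three}
A connected semisimple complex group $S$ has cocharacters $\lambda_1,\lambda_2,\lambda_3$ with the following property. Let $v\neq0$ be a vector in an $S$-module over an extension of $\C$, and let $m_i(v)$ be the largest weight of $\lambda_i$ occurring in $v$. Then $m_1(v)+m_2(v)+m_3(v)\geqslant0$, and equality implies that $v$ is fixed by $S$.
\end{lemma}

\begin{proof}
Let $\mathfrak k$ be a compact form of $\mathfrak s={\rm Lie}(S)$. The pairs $(a,b)\in i\mathfrak k\times i\mathfrak k$ that generate $\mathfrak s$ and have $a$, $b$, $a+b$ regular form a nonempty open set. Map such a pair to the three points of the Weyl chamber that are conjugate to $a$, $b$, $a+b$. This map is a submersion. Indeed, the kernel of its codifferential consists of the triples $(c_1,c_2,c_3)$ centralizing $a$, $b$, $a+b$ respectively and satisfying $c_1+c_3=c_2+c_3=0$; then $c_3$ is central, hence zero. So we can choose all three points rational. After scaling, we obtain cocharacters whose differentials $a_1,a_2,a_3\in i\mathfrak k$ generate $\mathfrak s$ and have sum zero.

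For a given module, the assertion concerns constructible sets defined over $\C$, so we may assume that the field is $\C$. Take a $\mathfrak k$-invariant Hermitian form and let $\|v\|=1$. Then $\langle a_iv,v\rangle\leqslant m_i(v)$, with equality only if $v$ is an eigenvector of $a_i$. The left-hand sides have sum zero. If $\sum m_i(v)=0$, the line through $v$ is therefore $\mathfrak s$-stable, and $v$ is fixed.
\end{proof}

\begin{proposition}\label{deg}
Let $\rho$ be an invariant representation of a free group $A$, and let $B*C$ be a free factor of $A$ with $C$ of rank $3$. Then $s(\rho|_C)\geqslant s(\rho|_B)$.
\end{proposition}

\begin{proof}
Let $S$ be a connected semisimple subgroup of dimension $s(\rho|_B)$ in the closure of $\rho(B)$. It is isomorphic to a group defined over $\C$, so Lemma \ref{three} provides $\lambda_1,\lambda_2,\lambda_3$. Let $\Omega'=\overline{\Omega(S^3)}$, let $(b_1,b_2,b_3)\in S^3(\Omega')$ be the generic point, and put $\mathcal O=\Omega'[[t]]$, $F=\Omega'((t))$. For a basis $y_1,y_2,y_3$ of $C$, put
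\[
h_i=\lambda_i(t)b_i,\qquad g_i=h_i\rho(y_i).
\]
Then $h=(h_1,h_2,h_3)$ is also a generic point of $S^3$ over $\Omega$. Let $\rho'$ be obtained from $\rho$ by replacing $\rho(y_i)$ with $g_i$. It specializes to $\rho$ and lies in $\V(\rho)$ by Lemma \ref{gen}(b), so $\V(\rho')=\V(\rho)$. Suitable conjugates of $\rho$ and $\rho'$ over extension fields are generic points of this variety. Hence $s(\rho'|_C)=s(\rho|_C)$. It remains to show that the closure $H\subseteq G_F$ of $\langle g_1,g_2,g_3\rangle$ has a Lie algebra containing a copy of $\mathfrak s\otimes F$.

Let $P$ be a finite-dimensional $G$-module over $\C$. For an $H$-submodule $W\subseteq P_F$, let $W_0\subseteq P_{\Omega'}$ be the reduction of $W\cap P_{\mathcal O}$ modulo $t$. We claim that $W_0$ is $S$-stable. Put
\[
\delta(W)=\val\det(g_1g_2g_3|_W).
\]
Let $v$ generate the top exterior power of $W\cap P_{\mathcal O}$, and let $v_0\neq0$ be its reduction. We have $\det(g_i|_W)\,\lambda_i(t)^{-1}v=b_i\rho(y_i)v$, and the right-hand side is a primitive vector. Therefore
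\[
\val\det(g_i|_W)=-\val\big(\lambda_i(t)^{-1}v\big)\geqslant m_i(v_0).
\]
By Lemma \ref{three}, $\delta(W)\geqslant0$, and $W_0$ is $S$-stable if $\delta(W)=0$.

If $W$ is defined over $\Omega(h)$, then $\det(g_i|_W)$ and its inverse are integral over the normal ring $\Omega[h]=\Omega[S^3]$. So $\det(g_i|_W)$ is a unit of this ring. It is constant because $S$ is semisimple, and $\delta(W)=0$. Take a composition series $(P_j)$ of $P$ as a $\langle g_1,g_2,g_3\rangle$-module over $\Omega(h)$. Its layers remain semisimple over $F$. If $W'/P_{j-1}$ is a simple summand of $P_j/P_{j-1}$ over $F$, with complement $W''/P_{j-1}$, then
\[
\delta(W')+\delta(W'')=\delta(P_j)+\delta(P_{j-1})=0,
\]
so both terms vanish. Thus the additive function $\delta$ vanishes on all composition factors of $P_F$, and hence on all submodules. This proves the claim.

Apply the claim to the intersections of the ideal of $H$ with the finite-dimensional submodules of the regular representation of $G$. We find that the special fiber of the flat closure $\mathcal H\subseteq G_{\mathcal O}$ of $H$ is stable under translations by $S$. So it contains $S$. The flat group scheme $\mathcal H$ is smooth, since the characteristic is zero. Hence ${\rm Lie}(\mathcal H)$ is a free $\mathcal O$-module whose reduction contains $\mathfrak s$. By Whitehead's lemma $H^2(\mathfrak s,\cdot)=0$, this inclusion lifts to an embedding $\mathfrak s\otimes\mathcal O\to{\rm Lie}(\mathcal H)$.
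\end{proof}

\begin{corollary}\label{four}
Let $\rho$ be an invariant representation of a free group of rank $\geqslant7$, and let $B$ be a free factor of rank $4$. Then $\env(\rho|_B)$ is generic.
\end{corollary}

\begin{proof}
Let $B'$ be any free factor of rank $3$ of $B$. Choose $C$ of rank $3$ such that $B*C$ is a free factor. Proposition \ref{deg}, applied twice, gives
\[
s(\rho|_B)\leqslant s(\rho|_C)\leqslant s(\rho|_{B'})\leqslant s(\rho|_B).
\]
So $\env(\rho|_B)$ is dense on $B'$, and Lemma \ref{gen}(c) applies.
\end{proof}

\subsection{Passing to a $p$-adic polydisc}\label{s:padic}

From here until the last step of Section \ref{s:main}, we assume that property (b) of Theorem \ref{main} holds, and we aim at (c). Put $d=\dim X$.

The group $\Aut(F_n)$ has Kazhdan's property (T) \cite{KKN21}, and hence so does $\Gamma$. By a theorem of Lonjou and Urech \cite[Sect.\,1.1]{LU21}, a group of birational self-maps with property (T) acts by automorphisms on some birational model. Passing to its smooth locus, we assume that $X$ is smooth and $\Gamma$ acts by automorphisms.

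The variety $X$, the action and a point of $X$ come from a smooth model over a finitely generated subring of $k$. By Lech's lemma, this ring embeds in $\mathbb Z_p$ for some odd prime $p$ (see \cite{Be06}). It suffices to prove (c) over $\overline{\mathbb Q}_p$. Indeed, a map as in (c) can be spread out and specialized to the algebraic closure of the field of definition, preserving dominance and equivariance under finitely many generators. So we assume that $X$ has a smooth model over $\mathbb Z_p$ with a section, and that $k=\overline{\mathbb Q}_p$. We identify $k$ with $\C$ as abstract fields, so that Sections \ref{s:dense} and \ref{s:deg} apply.

The residue class of the section is a polydisc $U=\mathbb Z_p^d$, with coordinates $y_1,\ldots,y_d\in K:=\Qp(X)$. Let $R=\Qp\langle y_1,\ldots,y_d\rangle$ be the Tate algebra and $M\supseteq K$ its field of fractions, both with the Gauss norm. Put $\partial_j=\partial/\partial y_j$ and $\Theta=\bigoplus R\partial_j$.

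Choose $\Gamma_0\subseteq\Gamma$, normal and of finite index in $\Aut(F_n)$, acting trivially on $X(\mathbb Z/p^2)$. Every $\gamma\in\Gamma_0$ preserves $U$ and acts on $R$ with $\|\gamma-1\|\leqslant1/p$. Hence $\log\gamma\in\Theta$ is defined, and $\gamma^t=\exp(t\log\gamma)$ is a flow, analytic in $t\in\mathbb Z_p$ (see \cite{Pn14}, \cite{CX18}). Logarithms of commuting elements commute, and add under multiplication. The field $\Qp$ is algebraically closed in $M$, so $\gamma$ extends to an automorphism $\tilde\gamma$ of $\overline M$ over $k$.

\subsection{Finite-dimensionality}\label{s:fin}

Let $A$ be a finitely generated group and $L\colon A\to\Aut(F_n)$ a homomorphism. Put $A_0=L^{-1}(\Gamma_0)$ and $\xi(w)=\log L(w)$ for $w\in A_0$. The ring $\D=M[\partial_1,\ldots,\partial_d]$ of differential operators is Noetherian. It acts on the space of functions $A_0\to M$ through their values. Let $V(L)$ be the $\D$-submodule generated by the functions
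\[
\varphi_j(w)=\xi(w)y_j,\qquad 1\leqslant j\leqslant d,
\]
and let $V^m(L)$ be the $M$-span of the $\partial^\beta\varphi_j$ with $|\beta|\leqslant m$. Thus $V(L)$ consists of the functions $w\mapsto P(\xi(w))$, where $P\colon\Theta\to M$ is a differential operator.

The group $A_0$ acts on functions by $(a\varphi)(w)=\varphi(a^{-1}wa)$. This action commutes with $\D$. If $\varphi=P\circ\xi$, then $(a\varphi)(w)=P(e^{-{\rm ad}\,\xi(a)}\xi(w))$. So the pointwise limit
\[
\alpha(a)\varphi=\lim_{r\to\infty}p^{-r}(a^{p^r}\varphi-\varphi)\colon\quad w\mapsto P([\xi(w),\xi(a)])
\]
exists and lies in $V(L)$. The operator $\alpha(a)$ commutes with $\D$, and $a\varphi=\exp(\alpha(a))\varphi$ pointwise. Finite-dimensional $M$-spaces of functions are closed under pointwise limits. Therefore:

\vskip 1mm

$(*)$ {\it A finite-dimensional subspace of $V(L)$ is stable under $a$ if and only if it is stable under $\alpha(a)$. On such a subspace, $a=\exp\alpha(a)$ is a polynomial in $\alpha(a)$.}

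\vskip 1mm

For $\eta\in\Theta$ we have $[\xi(w),\eta]y_j=\sum_i\partial_i(\eta y_j)\varphi_i(w)-\eta\varphi_j(w)$. Since taking the commutator with $\eta$ does not raise the order of a differential operator, this gives
\begin{gather}
(\alpha(a)+\xi(a))V^m(L)\subseteq V^m(L),\label{f1}\\
\eta V^m(L)\subseteq V^m(L)\quad\mbox{if $\eta$ commutes with all $\xi(w)$.}\label{f2}
\end{gather}

We call $L$ {\it finite} if $V(L)$ is a union of finite-dimensional $A_0$-modules. In this case choose such a module $E\supseteq V^0(L)$. The filtration of $V(L)=\D E$ by the order of operators shows that $V(L)$ and $E$ have the same composition factors. So $\Sigma(L):=\Sigma(V(L))=\Sigma(E)$ is a finite set of germs of $A$ over $\overline M$.

For $\gamma\in\Gamma_0$, applying $\gamma$ to the values of functions gives a semilinear isomorphism
\begin{equation}\label{conj}
V(L)\to V(\gamma L\gamma^{-1}),
\end{equation}
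which is compatible with $\D$ and with the operators $\alpha(a)$.

\begin{proposition}\label{fin}
Let $A=F_J$, and let $i\neq i'$ lie outside $J$. Then $\nu_i|_A$ and $\nu_{i'}|_A$ are finite, and $\Sigma(\nu_i|_A)=\Sigma(\nu_{i'}|_A)$.
\end{proposition}

\begin{proof}
Put $L_1=\nu_i|_A$, $L_2=\nu_{i'}|_A$ and $L_3(w)=L_1(w)L_2(w)$. The images of $L_1$ and $L_2$ commute. The three homomorphisms are conjugate under $\Aut(F_n)$: indeed, $L_3$ is $\nu_i$ for the basis in which $x_{i'}$ is replaced by $x_{i'}x_i^{-1}$. In particular, they have the same $A_0$. Write $\xi_l$, $V_l$, $V_l^m$ for the objects attached to $L_l$. Since $\xi_3=\xi_1+\xi_2$, we have $V_3\subseteq W:=V_1+V_2$. Since $[\xi_1(w),\xi_1(a)]=[\xi_3(w),\xi_1(a)]$, and likewise for $\xi_2$, we have
\begin{equation}\label{f3}
\alpha(a)W\subseteq V_3 .
\end{equation}
Here $\alpha(a)$ is well defined on $W$ by the limit formula, and $(*)$ holds for $W$.

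Let $W_{\rm f}$ be the sum of the finite-dimensional $\alpha$-stable subspaces of $W$. It is a $\D$-submodule. Denote images in $\overline W=W/W_{\rm f}$ by a bar. The space $\overline W$ has no nonzero finite-dimensional $\alpha$-stable subspace. Indeed, let $E\subseteq W$ be a finite-dimensional lift of such a subspace, and let $a_1,\ldots,a_r$ generate $A_0$. There is a finite-dimensional $\alpha$-stable $E'$ with $\alpha(a_j)E\subseteq E+E'$ for all $j$. By $(*)$, $E+E'$ is stable under $A_0$, and hence under all $\alpha(a)$. So $E\subseteq W_{\rm f}$.

Next, $\overline V_1\cap\overline V_2=0$. To see this, put $E=\overline V_1\cap\overline V{}_2^m$. This space is finite-dimensional, so it lies in some $\overline V{}_1^l$. It is stable under all $\xi_1(a)$ by \eqref{f2}. If $\Psi$ is a product of operators $\alpha(\cdot)$ and $\varphi\in E$, then
\[
\alpha(a)\Psi\varphi=(\alpha(a)+\xi_1(a))\Psi\varphi-\Psi\xi_1(a)\varphi .
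\]
By \eqref{f1} and induction on the length of $\Psi$, all $\Psi E$ lie in $\overline V{}_1^l$. So they span a finite-dimensional $\alpha$-stable space, and $E=0$.

For any $L$, consider the quotient of $V(L)$ by the sum of its finite-dimensional $\alpha$-stable subspaces. Let $u(L)$ be the largest number of nonzero $\alpha$-stable $\D$-submodules of this quotient whose sum is direct. It is finite because the quotient is a Noetherian $\D$-module, and it is zero exactly when $L$ is finite. A nonzero $\alpha$-stable submodule of $\overline W$ is not killed by all $\alpha(a)$, so by \eqref{f3} it meets $\overline V_3$ nontrivially. Together with $\overline V_1\cap\overline V_2=0$, this gives
\[
u(L_3)\geqslant u(L_1)+u(L_2).
\]
The same inequality holds for the conjugates $L_l^g=gL_lg^{-1}$, $g\in\Aut(F_n)$. By \eqref{conj}, $u(L_l^g)$ depends only on the coset $\Gamma_0g$. As the $L_l$ are conjugate, the sum of $u(L_l^g)$ over all cosets does not depend on $l$. This sum is thus at least twice itself, so it is zero. All $L_l^g$ are therefore finite.

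Let $E\supseteq V_1^0$ be a finite-dimensional submodule of $V_1$, and put $E'=\sum_a\alpha(a)E$. Then $A_0$ acts trivially on $E/E'$ by $(*)$, and $E'\subseteq V_3$ by \eqref{f3}. So $\Sigma(L_1)\subseteq\Sigma(L_3)$, and likewise $\Sigma(L_1^g)\subseteq\Sigma(L_3^g)$ for all $g$. Summing the cardinalities over the cosets shows that these inclusions are equalities. The same applies to $L_2$.
\end{proof}

For a subgroup $N\subseteq A_0$, let $\res_N$ denote the restriction of functions to $N$.

\begin{lemma}\label{restr}
Let $L$ be finite, let $E\supseteq V^0(L)$ be a finite-dimensional submodule, and let $\pi$ be the representation of $A_0$ on $E$. Let $B\subseteq A_0$ be a subgroup, and let $N$ be a normal subgroup of $B$ on which $\env(\pi|_B)$ is dense. Then the $B$-modules $\res_NE$ and $\res_NV(L)$ have the same set of germs as $\pi|_B$.
\end{lemma}

\begin{proof}
The module $\res_NE$ is a quotient of $\pi|_B$, and $\res_NV(L)=\D\,\res_NE$ has the same composition factors as $\res_NE$. This gives one inclusion.

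For the other, let $\mathfrak e\subseteq{\rm End}(E)$ be the span of the $\alpha(a)$, $a\in N$. The matrix entries of $\alpha(a)|_E$ are linear combinations of the expressions $P([\xi(w),\xi(a)])$ with fixed $P$ and $w$. As functions of $a$, they lie in $V(L)$. Hence the $B$-module $\mathfrak e^*$ embeds in $\res_NV(L)$. By $(*)$, an element of the closure of $\pi(B)$ that acts trivially on $\mathfrak e$ commutes with $\pi(N)$. By the density assumption, it acts trivially in the envelope. So these elements form a virtually solvable group, and $\Sigma(\pi|_B)=\Sigma(\mathfrak e)\subseteq\Sigma(\res_NV(L))$.
\end{proof}

\subsection{A representation of $F_n$ over the field $M$}\label{s:glue}

\begin{proposition}\label{rho}
There are a semisimple Lie algebra $\g\neq0$ over $M$ and a generic representation $\rho\colon F_n\to\Aut(\g)$ such that:
\begin{enumerate}[\rm(a)]
\item $\rho\circ\gamma\cong\tilde\gamma\rho$ for all $\gamma\in\Gamma_0$;
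\item for every basis, every $J$ with $2\leqslant|J|\leqslant4$ and every $i\notin J$, the set of germs of $\rho|_{F_J}$ is $\Sigma(\nu_i|_{F_J})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work over $\overline M$. Fix a basis ${\bf x}$, and let $|J|\leqslant n-2$. By Proposition \ref{fin}, the set $\Sigma_J=\Sigma(\nu_i|_{F_J})$ does not depend on $i\notin J$. It is $F_J$-stable. Indeed, for $a\in F_J$, replacing $x_i$ by $x_ia$ changes $\nu_i|_{F_J}$ into $w\mapsto\nu_i(awa^{-1})$ and does not change $\nu_{i'}|_{F_J}$ for $i'\neq i$. So Proposition \ref{fin} shows that the $a$-conjugate of $\Sigma_J$ is $\Sigma_J$. Let $\rho_J=\rho_{{\bf x},J}$ be the dense representation of $F_J$ with this set of germs. Lemma \ref{restr}, with $N=B$, gives $\rho_I=\env(\rho_J|_{F_I})$ for $I\subseteq J$. From \eqref{conj} we obtain
\begin{equation}\label{eqv}
\rho_{\gamma{\bf x},J}\circ\gamma\cong\tilde\gamma\rho_{{\bf x},J}\qquad(\gamma\in\Gamma_0).
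\end{equation}

If $\gamma\in\Gamma_0$ preserves $F_J$ and fixes the other basis elements, then $\rho_{\gamma{\bf x},J}=\rho_{{\bf x},J}$. So $\rho_J$ is invariant. Since $n\geqslant9$, we may take $|J|=7$. Corollary \ref{four} now shows that $\rho_J$ is generic whenever $|J|=4$. By Lemma \ref{gen}(a),
\[
\rho_J|_{F_I}\cong\rho_I\quad\mbox{for $I\subseteq J$, $\ 2\leqslant|I|\leqslant|J|\leqslant4$.}
\]

For a pair $I$, there is therefore a unique extension $\rho^I$ of $\rho_I$ to $F_n$ that is isomorphic to $\rho_{I\cup\{j\}}$ on $F_{I\cup\{j\}}$ for each $j$. By Lemma \ref{uniq}, it is isomorphic to $\rho_J$ on $F_J$ whenever $J\supseteq I$ and $|J|\leqslant4$. If a pair $I'$ meets $I$, then $|I\cup I'\cup\{j\}|\leqslant4$, so $\rho^I\cong\rho^{I'}$ by the same lemma. Thus all $\rho^I$ are isomorphic to one representation $\rho_{\bf x}$, which satisfies (b) for the basis ${\bf x}$.

This representation does not depend on the ordering of ${\bf x}$. Let ${\bf x}'$ be obtained by replacing $x_n$ with $x_n^{-1}$ or $x_nx_{n-1}$. Let $J$ be $\{1,2,n-1,n\}$ or $\{1,2,j\}$ with $j\leqslant n-2$, and choose $i\leqslant n-2$ outside $J$. The group $F_J$ and the homomorphism $\nu_i|_{F_J}$ are the same for the two bases. So $\rho_{\bf x}\cong\rho_{{\bf x}'}$ by Lemma \ref{uniq}. By Nielsen's theorem, $\rho=\rho_{\bf x}$ does not depend on the basis at all, and (a) follows from \eqref{eqv} and Lemma \ref{uniq}. Hence $\rho$ is invariant, and it is generic by Lemma \ref{gen}(c).

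The sets $\Sigma_J$ are stable under ${\rm Gal}(\overline M/M)$. So $\rho$ is isomorphic to its Galois conjugates. As it has no nontrivial automorphisms, it descends to $M$.

Finally, suppose that $\g=0$. Let $L=\nu_3|_{\langle x_1,x_2\rangle}$ for the basis in Theorem \ref{main}(b). Then $\Sigma(L)=\varnothing$. So there are a subgroup $A_1\subseteq A_0$ of finite index and an integer $m$ such that $A_1^{(m)}$ fixes all $\varphi_j$. This means that $\xi(a^{-1}wa)=\xi(w)$ for $a\in A_1^{(m)}$ and $w\in A_0$. Hence $L(A_1^{(m+1)})$ acts trivially on $R$, and therefore on $X$. This contradicts Theorem \ref{main}(b).
\end{proof}

\subsection{An algebraicity criterion}\label{s:crit}

Let $q\in X(\Qp)$, and let $Z\subset X$ be an irreducible subvariety of codimension $c\geqslant1$ that passes through $q$ and is smooth there. Choose local parameters $t_1,\ldots,t_d\in\mathcal O_{X,q}$ such that $t_1,\ldots,t_c$ define $Z$. Let $\Oh=\Qp[[t_1,\ldots,t_d]]$, let $\mathfrak m$ be its maximal ideal, and put $\mathfrak p=(t_1,\ldots,t_c)$. We write $\ord$ for the $\mathfrak m$-adic order. Expand $\Phi\in\Oh$ as
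\[
\Phi=\sum_{\beta\in\mathbb N^c}\Phi_\beta\,t_1^{\beta_1}\cdots t_c^{\beta_c},\qquad\Phi_\beta\in\Qp[[t_{c+1},\ldots,t_d]]=\Oh_{Z,q}.
\]

Call a finite-dimensional subspace $T\subset\mathcal O_{Z,q}$ {\it admissible} if $1\in T$ and $(\partial/\partial t_i)T\subseteq T^2$ for $i>c$. Here $T^l$ is the span of the products of $l$ elements, and $T^l=0$ for $l<0$. Put
\[
\T_j(T)=\{\Phi\mid\Phi_\beta\in T^{|\beta|+j}\mbox{ for all }\beta\}.
\]
These spaces are $\mathfrak p$-adically closed. They satisfy $\T_j\T_l\subseteq\T_{j+l}$ and $(\partial/\partial t_i)\T_j\subseteq\T_{j+1}$ for all $i$.

Let $X'$ be an affine neighborhood of $q$ on which the $t_i$ are \'etale coordinates. Let $T_0\ni1$ be a finite-dimensional space generating $\Qp[X']$. Choose $e$ with $(\partial/\partial t_i)T_0\subseteq T_0^e$ for all $i$. Then $T=T_0^e|_Z$ is admissible and $T_0\subseteq\T_1(T)$. In particular, every finite subset of $\mathcal O_{Z,q}$ lies in an admissible space. So the union $\T$ of all $\T_j(T)$ is a ring. It contains $\mathcal O_{X,q}$ and is stable under the $\partial/\partial t_i$.

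\begin{lemma}\label{tame}
Let $\gamma$ be an automorphism of $\mathcal O_{X,q}$ with $\gamma t_i-t_i\in\mathfrak p^2$ for all $i$. Then the derivation $\log\gamma$ of $\Oh$ preserves $\T$.
\end{lemma}

\begin{proof}
For large $T$ we have $\gamma t_i-t_i\in\T_1(T)\cap\mathfrak p^2\subseteq\T_{-1}(T^3)$. Taylor's formula
\[
\gamma\Phi=\sum_{\mu\in\mathbb N^d}\frac{(\gamma t-t)^\mu}{\mu!}\frac{\partial^{\mu}\Phi}{\partial t^\mu}
\]
shows that $\gamma$ preserves every $\T_j(T^3)$. It also shows that $(\gamma-1)\mathfrak p^l\subseteq\mathfrak p^{l+1}$. So the series for $\log\gamma$ converges $\mathfrak p$-adically and preserves $\T_j(T^3)$.
\end{proof}

\begin{proposition}\label{crit}
Let $\Lambda$ be a countable group of automorphisms of the $\Qp$-algebra $\mathcal O_{X,q}$ such that $\bigcap_{\gamma\in\Lambda}\gamma\mathfrak p=0$. Then every $\Lambda$-invariant element of the field of fractions of $\T$ is algebraic over $K$.
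\end{proposition}

\begin{proof}
Suppose that an invariant element $f=a/b$, with $a,b\in\T$, is transcendental over $K$. Fix $X'$ and an admissible $T$ such that $\bigcup_j\T_j(T)$ contains $a$, $b$ and $\Qp[X']$. Then $\dim T^l=O(l^{d-c})$. By B\'ezout's theorem on a projective model of $Z$, there is $\kappa$ such that $\ord g\leqslant\kappa l$ for all nonzero $g\in T^l$ and all $l$.

Fix an integer $r>d(\kappa+1)$. By Chevalley's lemma on complete local rings, there are $\gamma_1,\ldots,\gamma_N\in\Lambda$ with
\[
\mathfrak a:=\gamma_1\mathfrak p\cap\cdots\cap\gamma_N\mathfrak p\subseteq\mathfrak m^r .
\]
In a regular ring containing a field, if the associated primes of an ideal $\mathfrak a$ have height $\leqslant d$, then its symbolic powers satisfy $\mathfrak a^{(dl)}\subseteq\mathfrak a^l$ \cite[Thm.\,1.1]{HH02}. Hence, for all $m$,
\begin{equation}\label{symb}
\gamma_1\mathfrak p^m\cap\cdots\cap\gamma_N\mathfrak p^m\subseteq\mathfrak a^{(m)}\subseteq\mathfrak m^{r\lfloor m/d\rfloor}.
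\end{equation}

Choose $s\in\Qp[X']$ with $s(q)\neq0$ such that all $s\,\gamma_i^{-1}(t_j)$ lie in $\Qp[X']$, and put $b_1=s^db$. For a polynomial $P$ of degree $\leqslant D$ in each of $d+1$ variables, put
\[
F=P(t_1,\ldots,t_d,f),\qquad\Phi_i=b_1^D\,\gamma_i^{-1}(F).
\]
Since $f$ is invariant, $\Phi_i\in\T_{eD}(T)$ for some $e$ independent of $D$ and $P$. For $m\geqslant D$, the requirement that all $\Phi_i$ lie in $\mathfrak p^m$ therefore imposes $O(m^c(m+eD)^{d-c})=O(m^d)$ linear conditions on the $(D+1)^{d+1}$ coefficients of $P$. So there is $\varepsilon>0$ such that, for all large $D$, we can choose $P\neq0$ with all $\Phi_i\in\mathfrak p^m$ and $m\geqslant\varepsilon D^{1+1/d}$. We have $F\neq0$ by transcendence. Take $m$ maximal for this $P$, and let $\Phi=\Phi_i$ lie outside $\mathfrak p^{m+1}$.

The element $F\prod_j\gamma_j(b_1)^D$ is a multiple of each $\gamma_j(\Phi_j)$, so it lies in the left-hand side of \eqref{symb}. Its order is $\ord\Phi+(N-1)D\ord b_1$. Thus
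\[
\ord\Phi\geqslant r\lfloor m/d\rfloor-O(D).
\]
On the other hand, $0\neq\Phi_\beta\in T^{m+eD}$ for some $\beta$ with $|\beta|=m$. So
\[
\ord\Phi\leqslant m+\kappa(m+eD).
\]
Since $m/D\to\infty$, these inequalities contradict the choice of $r$.
\end{proof}

\subsection{The traces of $\rho$ are algebraic}\label{s:alg}

Fix any basis of $F_n$, and put $A=\langle x_1,\ldots,x_4\rangle$, $B=\langle x_1,x_2,x_3\rangle$ and $A_0=A\cap\nu_5^{-1}(\Gamma_0)$. The aim of this section is the following.

\begin{proposition}\label{alg}
For each $w\in B\cap A_0$, the element $\tr\rho(w)\in M$ is algebraic over $K$.
\end{proposition}

We will apply Proposition \ref{crit} to a subvariety on which the specializations of $\rho$ satisfy a relation. Two lemmas are needed.

\begin{lemma}\label{fam}
There are a nonempty open set $U'\subseteq U$, the automorphism group $G$ of a semisimple Lie algebra over $\Qp$, an analytic family $\rho_z\colon F_n\to G(\Qp)$, $z\in U'$, of specializations of $\rho$, a subgroup $A_1\subseteq A_0$ that is normal and of finite index in $A$, and an integer $m$, such that the following hold for all $z\in U'$.
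\begin{enumerate}[\rm(a)]
\item The group $\rho_z(A_1)$ lies in a compact open subgroup of $G^0(\Qp)$ on which the logarithm is a chart. For $i<j\leqslant4$, the set $\log\rho_z(A_1\cap\langle x_i,x_j\rangle)$ spans ${\rm Lie}(G)$, and the $p$-adic closure of $\rho_z(\langle x_i,x_j\rangle)$ is open.
\item If $\gamma\in\Gamma_0$ and $\gamma^{-1}z\in U'$, then $\rho_{\gamma^{-1}z}$ is conjugate to $\rho_z\circ\gamma$.
\item If $N\subseteq A_1\cap\ker\rho_z$ is a normal subgroup of $A$, then $\nu_5(N^{(m)})$ fixes $z$ and acts trivially on the tangent space at $z$. The same holds with $B$ and $\nu_4$ in place of $A$ and $\nu_5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=\nu_5|_A$. Let $E$ be the span of the $A_0$-translates of the functions $\partial^\beta\varphi_j$, $|\beta|\leqslant1$, and choose a basis of $E$ among these translates. All of them take values in the unit ball of $R$. By Cramer's rule, there is $s\in R\setminus\{0\}$ such that the coordinates of all translates are quotients by $s$ of elements of this ball. In particular, this holds for the matrix entries of the representation $\pi$ of $A_0$ on $E$.

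By Proposition \ref{rho}(b), $\env(\pi)\cong\rho|_{A_0}$. This isomorphism is unique, hence defined over $M$. So the identity component of the closure of $\pi(A_0)$ has a homomorphism $\theta$ to $\Aut(\g)$ with solvable kernel, and $\theta\circ\pi=\rho$ on a subgroup $A_1$ of finite index. Replacing $s$ by a multiple, we may assume that these objects, as well as $\g$ and $\rho$, are defined over $R[1/s]$, that the fibers of $\g$ are semisimple, and that the fibers of $\ker\theta$ have derived length $<m$. Do the same for $\nu_4|_B$, and shrink $A_1$ accordingly.

The structure constants of $\g$ and the entries of $\rho$ lie in a countable subring of $R[1/s]$. By Baire's theorem, there is $z_0\in U$ with $s(z_0)\neq0$ at which evaluation is injective on this subring. Then $\rho_{z_0}$ is dense on every $\langle x_i,x_j\rangle$. Semisimple Lie algebras are rigid, so near $z_0$ we may identify the fibers $\g_z$ analytically with $\g_{z_0}$. Put $G=\Aut(\g_{z_0})$.

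The group $\pi_{z_0}(A_0)$ is bounded, so $\rho_{z_0}(A)$ lies in a compact open subgroup $P$ of $G(\Qp)$. Let $P_1$ be a small open normal subgroup of $P$. Shrink $A_1$ so that $\rho_{z_0}(A_1)\subseteq P_1$, and choose $U'$ so small that $\rho_z\equiv\rho_{z_0}\bmod P_1$ on $A$. A compact Zariski dense subgroup of $G^0(\Qp)$ is open, because its Lie algebra is an ideal that projects nontrivially to each simple factor. So at $z_0$, finitely many of the logarithms in (a) form a basis of ${\rm Lie}(G)$. They remain a basis nearby. This proves (a).

By Proposition \ref{rho}(a), the two representations in (b) have the same image in the character variety. They are dense by (a), so they are conjugate.

To prove (c), let $h\in N^{(m-1)}$ and $w\in A_0$. Then $\pi_z(h)=1$, so $\xi(h^{-1}wh)$ and $\xi(w)$ have the same $1$-jet at $z$. We may replace $h$ by its conjugates under the powers of $w$. Hence these two fields have the same $1$-jet at every point $L(w)^tz$ with $t\in\mathbb Z$, and by continuity with $t\in\mathbb Z_p$. By uniqueness for analytic differential equations on the tangent bundle, their flows have the same $1$-jet at $z$. So $L(w^{-1}h^{-1}wh)$ has trivial $1$-jet at $z$. Taking $w\in N^{(m-1)}$ gives (c). The case of $B$ is the same.
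\end{proof}

\begin{lemma}\label{word}
Let $\tau\colon C*\langle x\rangle\to G(\Qp)$ be a homomorphism such that the closure of $\tau(C)$ is open. There are $u\in C*\langle x\rangle$ and a homomorphism $\tau'$ that agrees with $\tau$ on $C$, with $\tau'(x)$ as close to $\tau(x)$ as we wish, such that $\tau'(u)=1$ and the derivative of the word map $u$ with respect to $x$ is invertible at $\tau'$.
\end{lemma}

\begin{proof}
Put $g=\tau(x)$, and let $P\subseteq G^0(\Qp)$ be a compact open subgroup of the closure of $\tau(C)$. Consider the maps
\[
x\mapsto b_1(xc_1x^{-1})\cdots b_l(xc_lx^{-1})\,b,\qquad b_j,b\in P,\quad c_j\in P\cap g^{-1}Pg .
\]
The right logarithmic derivative at $x=g$ is $\sum_j\Ad(a_j)(1-\Ad(d_j))$, where $d_j=gc_jg^{-1}$ and $a_j=b_1d_1\cdots b_{j-1}d_{j-1}b_j$. The elements $a_j\in P$ and $d_j\in P\cap gPg^{-1}$ are arbitrary, and both groups are Zariski dense in $G^0$.

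Over $k$, the algebra spanned by $\Ad(G^0)$ is $\prod_i{\rm End}(\g_i)$, where the $\g_i$ are the simple ideals of ${\rm Lie}(G)$. The operators $\Ad(a)(1-\Ad(d))$ span a two-sided ideal that is nonzero in each factor, so they span the whole algebra. Their finite sums are thus Zariski dense in it, and one of these sums is invertible. Choose $b$ so that the corresponding map takes the value $1$ at $g$. Now approximate $b_j$, $c_j$, $b$ by elements of $\tau(C)$, and apply the implicit function theorem.
\end{proof}

\begin{proof}[Proof of Proposition {\rm\ref{alg}}]
We shrink $U'$ freely.

{\it Step 1: a submersion.} Let $\chi\colon U'\to(\Hom(A,G)\git G)(\Qp)$ map $z$ to $[\rho_z|_A]$. Its image lies in the smooth locus, where the quotient map is a principal bundle. Let $i\leqslant4$, and let $w\in A_1$ not involve $x_i$. Apply Lemma \ref{fam}(b) to $\nu_i(w)^{p^r}$ with $r\to\infty$. We find that
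\begin{equation}\label{flow}
\begin{gathered}
\mbox{$d\chi$ maps $\log\nu_i(w)$ to the velocity of the curve}\\
\mbox{obtained by replacing $\rho_z(x_i)$ with $\rho_z(x_i)\rho_z(w)^t$.}
\end{gathered}
\end{equation}
By Lemma \ref{fam}(a), these velocities span the tangent space. So $\chi$ is a submersion, and in particular an open map.

{\it Step 2: the subvariety $Z$.} By Lemma \ref{word} for $A=B*\langle x_4\rangle$, there is $u\in A$ such that $Z'=\{z\in U'\mid\rho_z(u)=1\}$ is nonempty and, after shrinking $U'$, the derivative of $u$ in $x_4$ is invertible at all $\rho_z$. So $Z'$ is a submanifold of codimension $c=\dim G$, and $z\mapsto[\rho_z|_B]$ is a submersion on $Z'$.

Let $\langle\!\langle u\rangle\!\rangle$ be the normal closure of $u$ in $A$, and put $N=(\langle\!\langle u\rangle\!\rangle\cap A_1)^{(m)}$. By Lemma \ref{fam}(c), $\nu_5(N)$ has trivial $1$-jet at every point of $Z'$. Conversely, suppose that $\nu_5(N)$ fixes $z\in U'$. For $h\in N$, the representations $\rho_z$ and $\rho_z\circ\nu_5(h)$ are conjugate and agree on $A$, so they are equal. Hence $\rho_z(N)=1$. The group $\rho_z(\langle\!\langle u\rangle\!\rangle)$ is then virtually solvable and normalized by the dense group $\rho_z(A)$. So it is trivial, and $z\in Z'$.

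Thus $Z'$ is the intersection of $U'$ with the fixed locus of $\nu_5(N)$, which is Zariski closed. The Zariski closure of $Z'$ therefore has no other points in $U'$. Shrinking $U'$ around a point of $Z'$ at which this closure is smooth, we obtain $Z'=Z(\Qp)\cap U'$ for an irreducible subvariety $Z$ that is smooth along $Z'$.

{\it Step 3: the point $q$ and the group $\Lambda$.} Apply Lemma \ref{word} to $B=\langle x_1,x_2\rangle*\langle x_3\rangle$. We obtain $u'\in B$ and $q\in Z'$ such that $\rho_q(u')=1$ and the derivative of $u'$ in $x_3$ is invertible at $\rho_q$. Put $N'=(\langle\!\langle u'\rangle\!\rangle\cap A_1)^{(m)}$, with the normal closure taken in $B$, and put $\Lambda=\nu_4(N')$. By Lemma \ref{fam}(c), $\Lambda$ fixes $q$ and has trivial $1$-jet there.

We use the notation of Section \ref{s:crit} and embed $R$ in $\Oh$ by Taylor expansion. If $\gamma\in\Gamma_0$ has trivial $1$-jet at $q$, then it is unipotent on every $\Oh/\mathfrak m^r$. So its $p$-adic and formal logarithms agree.

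We claim that $\bigcap_{\gamma\in\Lambda}\gamma\mathfrak p=0$. There are points $z\in Z'$ arbitrarily close to $q$ at which $\rho_z(u')$ projects nontrivially to every simple factor of $G^0$. At such a point, $\rho_z$ is dense on $\langle\!\langle u'\rangle\!\rangle$, and hence on $N'$. The span of $\log\rho_z(N')$ is an ideal, so it is all of ${\rm Lie}(G)$. By \eqref{flow} and the invertibility of the derivative of $u$, the fields $\log\gamma$, $\gamma\in\Lambda$, span the normal space to $Z'$ at $z$. So among them there are $\eta_1,\ldots,\eta_c$ such that $\det(\eta_it_j)_{i,j\leqslant c}$ is nonzero at $z$. On $Z'$, all such determinants are given by convergent power series on one fixed polydisc around $q$, which we may assume to contain $z$. Hence our determinant is nonzero in $\Oh/\mathfrak p$.

The ideal $\bigcap\gamma\mathfrak p$ is stable under $\Lambda$, and hence under the $\eta_i$. Suppose that it contains some $\Phi\in\mathfrak p^r\setminus\mathfrak p^{r+1}$. Then all $\eta_{i_1}\cdots\eta_{i_r}\Phi$ lie in $\mathfrak p$. Modulo $\mathfrak p$, they are the values of the polarized leading form of $\Phi$ on the normal components of the $\eta_i$. These components form a basis over the field of fractions of $\Oh/\mathfrak p$. So the leading form is zero, a contradiction. This proves the claim.

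{\it Step 4: the traces lie in the field of fractions of $\T$.} Let $M'$ be the intersection of this field with $M$, and let $E$ and $\pi$ be as in the proof of Lemma \ref{fam}. For $h\in N$, Step 2 shows that $\nu_5(h)$ satisfies the hypothesis of Lemma \ref{tame}. So $\partial^\beta\varphi_j(h)\in\T$. Since $N$ is normal, $\res_NE$ is spanned by an $A_0$-stable set of functions with values in $M'$. Hence the $A_0$-module $\res_NE$, and with it its envelope, is defined over $M'$.

For some $z\in U'$, the element $\rho_z(u)$ projects nontrivially to every simple factor. So the same is true of $\rho(u)$, and $\rho$ is dense on $N$. By Lemma \ref{restr}, the envelope of $\res_NE$ is $\rho|_{A_0}$. Thus $\tr\rho(w)\in M'$ for all $w\in A_0$.

Finally, $\Lambda$ fixes every $w\in B$. By Proposition \ref{rho}(a), it fixes $\tr\rho(w)$. So Proposition \ref{crit} applies to $\tr\rho(w)$ for $w\in B\cap A_0$.
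\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{s:main}

(b)$\Rightarrow$(c) Let $\overline K$ be the algebraic closure of $K$ in $\overline M$, and let $\sigma\in\Aut(\overline M/\overline K)$. By Proposition \ref{alg}, $\rho$ and $\sigma\rho$ have the same traces on a subgroup of finite index in each $\langle x_1,x_2,x_j\rangle$. So they have the same composition factors there, and hence the same germs. They are therefore isomorphic on each $\langle x_1,x_2,x_j\rangle$, and $\sigma\rho\cong\rho$ by Lemma \ref{uniq}. Consequently $[\rho]$ is a $\overline K$-point of the character variety. Its fiber is a single orbit, so we may assume that $\rho$ is defined over $\overline K$.

It remains to pass from $\overline K$ to $k(X)$ and from $\Gamma_0$ to $\Gamma$. Consider the group of pairs $(\gamma,\sigma)$, where $\gamma\in\Gamma$ and $\sigma\in\Aut(\overline K/k)$ extends the action of $\gamma$ on $k(X)$. It acts on the germs of $F_n$ over $\overline K$ by $\tau\mapsto\sigma\tau\circ\gamma^{-1}$. The stabilizer of the set $\Sigma(\rho)$ contains an open subgroup of ${\rm Gal}(\overline K/k(X))$, and it contains a pair over each $\gamma\in\Gamma_0$ by Proposition \ref{rho}(a). So it has finite index. The union of all translates of $\Sigma(\rho)$ is thus a finite $F_n$-stable set. It defines a dense representation $\rho^*\colon F_n\to\Aut(\g^*)$ with $\g^*\neq0$ and
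\[
\sigma\rho^*\cong\rho^*\circ\gamma\quad\mbox{for all pairs $(\gamma,\sigma)$.}
\]
Hence $[\rho^*]$ is a $k(X)$-point of $\Ch_n(\g^*)$, and the corresponding rational map $X\dashrightarrow\Ch_n(\g^*)$ is $\Gamma$-equivariant. We have to show that $\rho^*$ is generic.

For $|J|\geqslant2$, let $\mathfrak h_J\subseteq\g^*$ be the Lie algebra of the closure of $\rho^*(F_J)$. Every translate of $\rho$ is dense on $F_J$. So $\mathfrak h_J$ projects onto each simple ideal of $\g^*$, and is therefore semisimple. Since $\rho^*$ is invariant, Corollary \ref{four} and Lemma \ref{gen}(a) give $\mathfrak h_I=\mathfrak h_J$ for $I\subseteq J$, $|I|=2$, $|J|=4$. So all these $\mathfrak h_I$ coincide. This algebra is normalized by $\rho^*(F_n)$. It is thus an ideal, and hence equal to $\g^*$. By Lemma \ref{gen}(c), $\rho^*$ is generic.

\vskip 1mm

(c)$\Rightarrow$(a) Write $G=G^0\rtimes O$, where $O$ is the group of automorphisms preserving a pinning, and put $e=|O|$. The principal homomorphism $\iota\colon\SL_2\to G^0$ commutes with $O$. So there is $\omega\colon F_n\to O$ such that the component in (c) contains the classes of all representations $w\mapsto\iota(\tau(w))\omega(w)$, $\tau\in\Hom(F_n,\SL_2)$.

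We have $\tr\iota(g)^e=Q(\tr g)$ for a polynomial $Q$ with $Q'(2)\neq0$. Indeed, the derivative of $\mu^l+\mu^{-l}$ with respect to $\mu+\mu^{-1}$ at $\mu=1$ is $l^2$. If $\gamma$ acts trivially on $X$, then it acts trivially on the component. Taking the trace at $w^e$, we get
\[
Q(\tr\tau(\gamma w))=Q(\tr\tau(w))\quad\mbox{for all $\tau$ and $w$.}
\]
Both traces equal $2$ at the trivial representation, and $\Hom(F_n,\SL_2)$ is irreducible. Since $Q'(2)\neq0$, it follows that $\tr\tau(\gamma w)=\tr\tau(w)$ identically. By Horowitz's theorem \cite{Ho75}, for $n\geqslant3$ only inner automorphisms fix all $\SL_2$-characters of $F_n$. So $\gamma$ is inner.

\vskip 1mm

(a)$\Rightarrow$(b) The group $\nu_3(\langle x_1,x_2\rangle)$ is free of rank $2$ and meets $\Int(F_n)$ trivially.\quad$\square$

\subsection{Proofs of Corollaries \ref{prim}, \ref{dims} and Theorem \ref{min}}\label{s:cor}

For subgroups of $\Out(F_n)$, we apply Theorem \ref{main} to their preimages in $\Aut(F_n)$. We also use the following observation: if the map in Theorem \ref{main}(c) is generically finite, then $\Gamma\cap\Int(F_n)$ acts on $X$ through a finite group.

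\begin{proof}[Proof of Corollary {\rm\ref{prim}}]
The components of $\Ch_n(\g)$ have positive dimension. So for a primitive action the map in Theorem \ref{main}(c) is generically finite. This gives (a), and (b) follows from the observation.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{min}}]
By Theorem \ref{main}, $\dim X\geqslant(n-1)\dim\g\geqslant3n-3$. In the case of equality, $\g=\mathfrak{sl}_2$ and $k(X)$ is a finite extension of $k(Y)$, where $Y=\Ch_n(\mathfrak{sl}_2)$. Put $\widetilde Y=\Hom(F_n,\SL_2)=\SL_2^n$. The branch divisor on $\widetilde Y$ of the finite $k(\widetilde Y)$-algebra $k(X)\otimes_{k(Y)}k(\widetilde Y)$ is invariant under the preimage of $\Gamma$.

However, no prime divisor of $\widetilde Y$ is invariant under a subgroup of finite index in $\Aut(F_n)$. Indeed, the $(n-1)$-tuples that do not generate a Zariski dense subgroup of $\SL_2$ lie in a subvariety of codimension $\geqslant2$. So any $n-1$ coordinates of a general point of a divisor generate a dense subgroup. As in Lemma \ref{gen}(b),(c), an invariant divisor would then be stable under multiplication by $\SL_2$ in each coordinate, which is impossible.

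By purity of the branch locus and the simple connectedness of $\SL_2^n$, our algebra splits. So $k(X)$ embeds in $k(\widetilde Y)$ over $k(Y)$. The connected group $\SL_2$, acting by conjugation, fixes all elements algebraic over $k(Y)$. Hence the image lies in $k(\widetilde Y\git\SL_2)$. The subfield of invariants of $\Hom(F_n,\{\pm1\})$ in this field is $k(Y)$, so $k(X)$ is the field of invariants of a subgroup. Finally, $\Gamma$ permutes the finitely many embeddings, and a subgroup of finite index fixes ours.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{dims}}]
For $\Out(F_n)$, the lower bound is in Theorem \ref{min}, and the upper bound is in the final section of \cite{Po22}. For $\Aut(F_n)$, the observation above gives $\dim X>(n-1)\dim\g\geqslant3n-3$.

To attain $3n-2$, let $H\subset\Hom(F_n,\PGL_2)$ be the open set of stable points, and let $X$ be the geometric quotient $(H\times\mathbb P^1)/\PGL_2$. The kernel of the action of $\Aut(F_n)$ on $X$ lies in $\Int(F_n)$ by Theorem \ref{main}. The inner automorphism defined by $w\neq1$ acts on the fiber $\mathbb P^1$ over a general $[\rho]$ by $\rho(w)^{\pm1}\neq1$. So the action is faithful. The field $k(X)$ is the field of invariants of a Borel subgroup in $k(\PGL_2^n)$. The Cayley transform identifies it with the field of invariants of this triangular group in $k(\mathfrak{sl}_2^n)$, which is rational by \cite{Mi71}.
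\end{proof}

\subsection{Final remarks}\

(a) Theorem \ref{main} also restricts the kernels of birational actions. Let $n\geqslant9$, and let $N\neq1$ be a normal subgroup of $\Out(F_n)$ that meets the image of $\nu_3(\langle x_1,x_2\rangle)$ trivially. By the implication (b)$\Rightarrow$(a), the group $\Out(F_n)/N$ embeds in no group $\Bir(X)$ in characteristic zero. This applies whenever all nontrivial elements of $N$ are fully irreducible. By \cite{DGO17}, the normal closure of a suitable power of a fully irreducible element has this property.

\vskip 1mm

(b) The bound $n\geqslant9$ comes from the seven generators used in Corollary \ref{four} and the two further generators used in Proposition \ref{fin}. We do not know whether Theorem \ref{main} holds for $4\leqslant n\leqslant8$. The proof does not apply in positive characteristic.

\begin{thebibliography}{CDM26}

\bibitem[BL83]{BL83} H. Bass, A. Lubotzky, {\it Automorphisms of groups and of schemes of finite type}, Israel J. Math. {\bf 44} (1983), 1--22.

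\bibitem[Be06]{Be06} J. P. Bell, {\it A generalised Skolem--Mahler--Lech theorem for affine varieties}, J. London Math. Soc. (2) {\bf 73} (2006), 367--379.

\bibitem[Bo01]{Bo01} J.-B. Bost, {\it Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES {\bf 93} (2001), 161--221.

\bibitem[CDM26]{CDM26} S. Cantat, C. Dupont, F. Martin-Baillon, {\it Rigidity of the dynamics of ${\rm Aut}(F_n)$ on representations into a compact group}, {\tt arXiv:2603.09456} (2026).

\bibitem[CX18]{CX18} S. Cantat, J. Xie, {\it Algebraic actions of discrete groups: the $p$-adic method}, Acta Math. {\bf 220} (2018), 239--295.

\bibitem[DGO17]{DGO17} F. Dahmani, V. Guirardel, D. Osin, {\it Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. {\bf 245} (2017), no. 1156.

\bibitem[ELS01]{ELS01} L. Ein, R. Lazarsfeld, K. E. Smith, {\it Uniform bounds and symbolic powers on smooth varieties}, Invent. Math. {\bf 144} (2001), 241--252.

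\bibitem[FP92]{FP92} E. Formanek, C. Procesi, {\it The automorphism group of a free group is not linear}, J. Algebra {\bf 149} (1992), 494--499.

\bibitem[Ha26]{Ha26} L. Hanany, {\it Representations of ${\rm Aut}(F_n)$ and the baby Wiegold conjecture}, {\tt arXiv:2612.18979} (2026).

\bibitem[HH02]{HH02} M. Hochster, C. Huneke, {\it Comparison of symbolic and ordinary powers of ideals}, Invent. Math. {\bf 147} (2002), 349--369.

\bibitem[Ho75]{Ho75} R. Horowitz, {\it Induced automorphisms on Fricke characters of free groups}, Trans. Amer. Math. Soc. {\bf 208} (1975), 41--50.

\bibitem[KKN21]{KKN21} M. Kaluba, D. Kielak, P. W. Nowak, {\it On property {\rm(T)} for ${\rm Aut}(F_n)$ and ${\rm SL}_n(\mathbb Z)$}, Ann. of Math. {\bf 193} (2021), 539--562.

\bibitem[KLM09]{KLM09} M. Kapovich, B. Leeb, J. Millson, {\it Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity}, J. Differential Geom. {\bf 81} (2009), 297--354.

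\bibitem[LU21]{LU21} A. Lonjou, C. Urech, {\it Actions of Cremona groups on ${\rm CAT}(0)$ cube complexes}, Duke Math. J. {\bf 170} (2021), 3703--3743; {\tt arXiv:2001.00783}.

\bibitem[Lu73]{Lu73} D. Luna, {\it Slices \'etales}, M\'em. Soc. Math. France {\bf 33} (1973), 81--105.

\bibitem[Mi71]{Mi71} T. Miyata, {\it Invariants of certain groups {\rm I}}, Nagoya Math. J. {\bf 41} (1971), 69--73.

\bibitem[Pn14]{Pn14} B. Poonen, {\it $p$-adic interpolation of iterates}, Bull. London Math. Soc. {\bf 46} (2014), 525--527.

\bibitem[Po22]{Po22} V. L. Popov, {\it Faithful actions of automorphism groups of free groups on algebraic varieties}, {\tt arXiv:2207.08912} (2022).

\bibitem[Ri88]{Ri88} R. W. Richardson, {\it Conjugacy classes of $n$-tuples in Lie algebras and algebraic groups}, Duke Math. J. {\bf 57} (1988), 1--35.

\end{thebibliography}
\end{document}
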